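\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{main-theorem}{Main Theorem}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{claim}[proposition]{Claim}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\ZZ{{\mathbb Z}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\U{{\mathcal U}}
\def\D{{\mathcal D}}
\def\eps{\varepsilon}
\def\rot{\operatorname{rot}}
\def\dist{\operatorname{dist}}

\begin{document}

\title[Generic strong scarring]{Generic Semiclassical Concentration on Hyperbolic Orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P(h)=-h^2\Delta_g+V$ on a closed oriented surface. We prove that for an open and dense set of smooth potentials, every saddle point of $V$ gives rise to exact eigenfunctions which concentrate entirely on a hyperbolic closed orbit. If $A$ is microlocally the identity near that orbit, they satisfy
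\[ \|(I-A)u\|\le C\,\bigl(\log(1/h)\bigr)^{-1/2}\|u\|. \]
This is the order of magnitude of Christianson's lower bound. Thus the strongest form of scarring, found by Colin de Verdi\`ere and Parisse in a completely integrable example, is generic and stable under perturbation.
\end{abstract}
\maketitle

\section{Introduction}

We begin with two consequences of our result in configuration space. Let $(X,g)$ be a closed, connected, oriented Riemannian surface, let $V\in C^\infty(X;\R)$, and consider
\[ P(h)u=Eu,\qquad P(h)=-h^2\Delta_g+V,\qquad \|u\|_{L^2(X)}=1 . \]
For $V$ in an open dense set, we find near each saddle point of $V$ an arc which is the projection of a \emph{hyperbolic} closed orbit, and a sequence of eigenfunctions with $h\to0$, such that
\[ \int_{X\setminus U}|u|^2\,dx\le \frac{C_U}{\log(1/h)} \]
for every neighbourhood $U$ of the arc. Secondly, for $V$ in a residual set, each saddle point $x_0$ carries a sequence of eigenfunctions with $|u|^2dx\rightharpoonup\delta_{x_0}$; see \S\ref{s:app}.

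Here is the general statement. Let $p=|\xi|_g^2+V(x)$. Let $\M\subset C^\infty(X;\R)$ be the open dense set of Morse functions with distinct critical values. Each of them has a saddle, unless $X$ is a sphere and there are only two critical points. If $x_0$ is a saddle and $E_c=V(x_0)$, then each level $\{p=E\}$ slightly above $E_c$ contains a small hyperbolic closed orbit $\gamma_E$, the Lyapunov orbit, which oscillates across the pass. We write $s(E)$ for its action, $\tau(E)$ for its period, and $k(E)=s(E)/\tau(E)$.

\begin{main-theorem}
For each $\delta>0$ there is an open dense set $\U\subset\M$ with the following property. Let $V\in\U$, let $x_0$ be a saddle of $V$, and let $M\ge1$. Then there are a compact interval $\mathcal I\subset(E_c,E_c+\delta)$, a number $h_0>0$, and a set $\mathcal E$ with $\operatorname{meas}(\mathcal E\cap(0,t))=O(t^M)$, such that for every $h\in(0,h_0)\setminus\mathcal E$ there is an eigenfunction
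\[ P(h)u(h)=E(h)u(h),\qquad E(h)\in\mathcal I,\qquad \|u(h)\|=1, \]
and this family satisfies
\begin{equation}\label{main}
\|Qu(h)\|\le C_Q\,\bigl(\log(1/h)\bigr)^{-1/2}
\end{equation}
for every $Q\in\Psi_h^0(X)$ whose principal symbol vanishes on $\bigcup_{E\in\mathcal I}\gamma_E$.

In particular, along any sequence $h\to0$ outside $\mathcal E$ with $E(h)\to E$, the semiclassical measure of $u(h)$ is the invariant probability measure on $\gamma_E$, and \eqref{main} holds for $Q=I-A$ whenever $A$ is microlocally the identity near $\gamma_E$.
\end{main-theorem}

Whether eigenfunctions can concentrate on an unstable periodic orbit has been a central question since Heller observed scars \cite{He}. Christianson \cite{Ch}, generalizing Colin de Verdi\`ere--Parisse \cite{CVP} and Burq--Zworski \cite{BZ}, proved the lower bound $\|(I-A)u\|\ge C^{-1}(\log(1/h))^{-1/2}$. He also raised the question of finding a global condition on the flow which removes the logarithm. To our knowledge, complete concentration of exact eigenfunctions on a hyperbolic closed orbit was previously known only for integrable systems \cite{CVP,TZ}. It is impossible for Anosov geodesic flows \cite{An,DJN}. For quantum cat maps, half of the mass can concentrate \cite{FND}. Near a general hyperbolic orbit in dimension two there are concentrating quasimodes \cite{EN}, but their width, of order $h/\log(1/h)$, is far larger than the mean level spacing $h^2$.

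The Main Theorem shows that integrability is not needed, and that for Schr\"odinger operators on surfaces no generic condition can remove the logarithm uniformly in the energy. The potentials we find have transverse homoclinic orbits. We stress that the energy $E$ is produced by the proof and cannot be prescribed. We use the change of the dynamics with the energy, so nothing is claimed about the Laplacian of a fixed metric.

The proof has a classical half and a quantum half. The classical half produces elliptic orbits which spend all but a bounded time near $\gamma_E$. The \emph{multipliers} and the \emph{trace} of a closed orbit are those of its linearized Poincar\'e map in the energy level.

\begin{theorem}\label{t1}
The set $\U$ can be chosen so that the following holds for each $V\in\U$ and each saddle. There are a compact interval $\mathcal I_0\subset(E_c,E_c+\delta)$ and a constant $C$ such that, for every large integer $n$, some closed orbit with multipliers $e^{\pm i}$ has energy $E_n$, least period $T_n$ and action $S_n$ satisfying
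\[ E_n\in\mathcal I_0,\qquad n/C\le T_n\le Cn,\qquad S_n\le k(E_n)T_n+C . \]
\end{theorem}

The quantum half constructs quasimodes on such orbits, for periods up to a small multiple of $\log(1/h)$.

\begin{theorem}\label{t2}
Let $\mathcal I_0$ be a compact interval of regular values of $p$, and let $N\ge1$. There is a constant $C_N$ with the following property. Suppose a closed orbit has energy $E_*\in\mathcal I_0$, least period $T\ge\pi$, action $S$ and multipliers $e^{\pm i}$. If $h_1\le e^{-C_NT}$, there is a real $C^1$ function $\widetilde E$ on $[h_1,h_1+h_1^3]$ such that
\[ |\widetilde E(h)-E_*|\le4h,\qquad \dist\bigl(\widetilde E(h),\operatorname{Spec}P(h)\bigr)\le h^N,\qquad
\Bigl|h\widetilde E'(h)-\frac ST\Bigr|\le h^{1/4}. \]
\end{theorem}

To pass from quasimodes to eigenfunctions we compare the speeds of eigenvalues, an idea due to Hassell \cite{Ha}; see also \cite{GH}. Our parameter is $h$ itself, so the speed is the kinetic energy. It turns out that $\gamma_E$ is the unique minimizer of the mean kinetic energy on its level. An eigenvalue moving as slowly as $\widetilde E$ must therefore belong to an eigenfunction concentrated on $\gamma_E$.

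Several other ingredients have a history. The link between homoclinic tangencies and elliptic orbits goes back to Newhouse \cite{Ne}; see also \cite{DGG}, and \cite{LT} for tangencies of Lyapunov orbits near a special connection. The idea of following the periodic orbits of a horseshoe until it disappears comes from \cite{YA}. Area arguments for homoclinic orbits of $\gamma_E$ go back to Conley and McGehee; see \cite{Co} for the local geometry, and \cite{BGS,dPS} for existence results under additional global hypotheses. Here an estimate of the Maslov index replaces such hypotheses. Theorem \ref{t2} is the construction of \cite{Ra,PU}, with exponential control of the constants in the manner of \cite{CR}.

In \S\ref{s:pre} we study the flow near the saddle and prove the minimizing property. In \S\ref{s:rot} we estimate the Maslov index and deduce that $\gamma_E$ always has a homoclinic orbit. Theorem \ref{t1} is proved in \S\ref{s:t1}. Theorem \ref{t2} and the Main Theorem are proved in \S\ref{s:t2}, and \S\ref{s:app} treats concentration at the saddle itself.

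\section{Preliminaries}\label{s:pre}

We use the semiclassical calculus of \cite{Zw} and standard hyperbolic dynamics as in \cite{KH}. Put $\alpha=\xi\cdot dx$, $\omega=d\alpha$ and $\Phi_t=\exp tH_p$. Then $\alpha(H_p)=2|\xi|^2$. For an orbit segment, $T$ denotes its duration and $S=\int\alpha$ its action. Along a smooth family of closed orbits, $dS/dE=T$.

Fix a potential in $\M$ and one of its saddles. Until the end of \S\ref{s:t1}, $V$ ranges over a small neighbourhood $\N$ of this potential, $x_0$ is the continuation of the saddle, and $z_0=(x_0,0)$.

The linearization of $H_p$ at $z_0$ has eigenvalues $\pm\lambda,\pm i\nu$, with $\lambda,\nu>0$. A local centre manifold $Z$ is a symplectic surface on which $p$ has a nondegenerate minimum. It is therefore filled by closed orbits, the $\gamma_E$, and is unique. It is $C^m$ near $z_0$ for every $m$, and it is smooth elsewhere because the $\gamma_E$ are hyperbolic. Hence $Z$ is smooth. The isochore Morse lemma \cite{CVV} and the relative Darboux theorem give symplectic coordinates $z=(y_1,\eta_1,y_2,\eta_2)$ centred at $z_0$ in which, with
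\[ w=\eta_1+iy_1,\qquad \zeta=\eta_2+iy_2,\qquad J=|\zeta|^2/2, \]
we have $Z=\{w=0\}$ and
\begin{equation}\label{nf}
p=E_c+f(J)+\frac\lambda2(\eta_1^2-y_1^2)+R,\qquad f(0)=0,\quad f'(0)=\nu .
\end{equation}
Here $R$ is a quadratic form in $(y_1,\eta_1)$ whose coefficients are smooth and vanish at $z=0$. On $\gamma_E$ we have $f(J)=E-E_c$ and
\[ s=2\pi J,\qquad \tau=s'=2\pi/f'(J),\qquad k=Jf'(J). \]
In particular $k(E_c)=0$ and $k'(E_c)=1$.

Fix a small $r>0$ and put $B=\{|z|\le r\}$, $B'=\{|z|\le r/2\}$. Then take $\eps_0<\delta$ much smaller, and put $\Sigma=p^{-1}([E_c,E_c+\eps_0])$. We always write $\eps=E-E_c$. The construction of \eqref{nf} is continuous in $V$ with a loss of finitely many derivatives, and the estimates below use finitely many derivatives. Consequently $r$, $\eps_0$ and the constants in Lemmas \ref{l:vir}, \ref{l:pass}, \ref{l:rot} and \ref{l:cont} can be chosen uniformly on $\N$, and the function $\varrho$ below depends continuously on $V$.

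\begin{lemma}\label{l:vir}
There is a smooth real function $F$ such that
\[ \varrho:=2|\xi|^2-k(p)+H_pF \]
satisfies $C^{-1}|w|^2\le\varrho\le C|w|^2$ on $\Sigma\cap B$, and $\varrho\ge C^{-1}$ on $\Sigma\setminus B'$.
\end{lemma}

\begin{proof}
The form $\alpha_0=\eta_1dy_1+\frac12(\eta_2dy_2-y_2d\eta_2)$ is a primitive of $\omega$. Both $\alpha_0$ and $\alpha$ vanish at $z_0$, so $\alpha_0-\alpha=dF_0$ with $F_0=O(|z|^2)$. By \eqref{nf},
\begin{align*}
\alpha_0(H_p)&=Jf'(J)+\lambda\eta_1^2+O(|z||w|^2),\\
k(p)&=Jf'(J)+\tfrac\lambda2(\eta_1^2-y_1^2)+O(|z||w|^2).
\end{align*}
Hence on $\Sigma\cap B$,
\begin{equation}\label{loc}
2|\xi|^2-k(p)+H_pF_0=\tfrac\lambda2|w|^2+O(|z||w|^2).
\end{equation}
On $B\cap\{p=E_c\}$ we have $|z|\le C|w|$, so there \eqref{loc} is at least $c|z|^2$.

Next let $F_1=-a\langle dV,\xi\rangle_g$, with $a>0$ small. Then $F_1=O(|z|^2)$ and
\[ 2|\xi|^2+H_pF_1=2|\xi|^2-2a\operatorname{Hess}V(\xi,\xi)+a|dV|^2\ge|\xi|^2+a|dV|^2 . \]
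This is at least $c|z|^2$ in $B$. It is positive on $\{p=E_c\}\setminus\{z_0\}$, since $x_0$ is the only critical point on its level.

Put $F=\chi F_0+(1-\chi)F_1$, where $0\le\chi\le1$ is supported in $B'$, equals $1$ near $z_0$, and is a slowly varying function of $\log|z|$. Since $H_p=O(|z|)$, the term $(F_0-F_1)H_p\chi$ is an arbitrarily small multiple of $|z|^2$. As $k(E_c)=0$, we get $\varrho>0$ on $\{p=E_c\}\setminus\{z_0\}$. Near $z_0$ the lemma is \eqref{loc}. Elsewhere it follows by compactness once $\eps_0$ is small.
\end{proof}

The \emph{excess} of an orbit segment in $\Sigma$ is $D=\int\varrho\,dt\ge0$. Thus
\begin{equation}\label{exc}
D=S-k(E)T+O(1),\qquad\text{and}\qquad D=S-k(E)T\ \text{ for closed orbits.}
\end{equation}
On a half-orbit of finite excess, $\varrho\to0$. Such a half-orbit therefore tends to $\gamma_E$, or to $z_0$ if $E=E_c$.

By \eqref{nf}, $H_p^2|w|^2=4\lambda^2|w|^2+O(|z||w|^2)\ge\lambda^2|w|^2$ in $B$. If an orbit stays in $B$ for $t_1\le t\le t_2$, then $|w(t)|^2$ is convex, and the maximum principle gives
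\begin{equation}\label{conv}
|w(t)|^2\le|w(t_1)|^2e^{-\lambda(t-t_1)}+|w(t_2)|^2e^{-\lambda(t_2-t)} .
\end{equation}
So a closed or homoclinic orbit in $\Sigma\setminus Z$ must leave $B$, and has $D\ge C^{-1}$.

For an orbit segment with $0<\eps\le\eps_0$, a \emph{quiet interval} is a maximal time interval on which $z\in B$ and $|w|\le\eps$.

\begin{lemma}\label{l:pass}
There are at most $C(1+D)$ quiet intervals. On each of them $|\zeta|\asymp\eps^{1/2}$ and $\int|w|^2dt\le C\eps^2$. The remaining time is at most $C(1+D)\log(1/\eps)$.
\end{lemma}

\begin{proof}
The second assertion follows from \eqref{nf} and \eqref{conv}. It shows that the orbit is in $B'$ during quiet intervals. The time spent outside $B'$ is at most $CD$, and each crossing of $B\setminus B'$ takes time at least $C^{-1}$. So at most $C(1+D)$ visits to $B$ reach $B'$. By convexity each visit contains at most one quiet interval. By \eqref{conv} the rest of the visit lasts at most $C\log(1/\eps)$.
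\end{proof}

\section{Symplectic Geometry and Homoclinic Orbits}\label{s:rot}

Using the Levi-Civita connection, write a tangent vector to $T^*X$ as $v=(Y,\Xi)$ with $Y,\Xi\in T_xX$. The linearized flow is the Jacobi equation $Y'=2\Xi$, $\Xi'=-K(t)Y$, with $K(t)$ symmetric. Let $\det(v_1,v_2)\in\C$ be the determinant of the vectors $\Xi_j+iY_j$ in an oriented orthonormal basis. It is nonzero when $v_1,v_2$ span a Lagrangian plane. Hence
\begin{equation}\label{iso}
v\mapsto\det(H_p,v)\quad\text{is a real linear isomorphism}\quad \ker dp/\R H_p\to\C .
\end{equation}
Given an orbit segment and $v\in\ker dp\setminus\R H_p$ at its initial point, let $\rot$ be the increment of $\arg\det(H_p,d\Phi_tv)$ along the segment.

We recall a classical fact of Sturm theory \cite{Ar}. Since $p$ is strictly convex in $\xi$, a Lagrangian plane carried by the flow meets the vertical plane only at isolated times, and always crosses it in the positive sense. It follows that
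\begin{equation}\label{pos}
\rot\ge-2\pi,
\end{equation}
and that the component $Y(t)$ of $d\Phi_tv$ is parallel to $\dot x(t)$ only at isolated times.

\begin{lemma}\label{l:rot}
For $0<\eps\le\eps_0$, every orbit segment and every $v$ satisfy
\[ \bigl|\rot-2\pi T/\tau(E)\bigr|\le C(1+D)\log(1/\eps). \]
\end{lemma}

\begin{proof}
The argument changes at a bounded rate. By Lemma \ref{l:pass}, it suffices to show that the error on each quiet interval is $O(1)$. There we may use the determinant formed with the complex coordinates $(w,\zeta)$. Indeed, the two arguments represent the same Maslov class, so their difference lifts to a bounded function on the bundle of Lagrangian planes over $B$.

The components of $H_p$ are $H_w=O(|w|)$ and $H_\zeta=if'(J)\zeta+O(|w|^2)$. Put $\tilde v=d\Phi_tv-\beta(t)H_p$, with $\beta$ chosen so that $\tilde v_\zeta/\zeta$ is real. From $dp(\tilde v)=0$ we get $|\tilde v_\zeta|\le C\eps^{1/2}|\tilde v_w|$. Hence $\tilde v_w\ne0$, and the determinant is $-if'(J)\zeta\tilde v_w(1+O(\eps))$.

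Since $f(J)=\eps+O(|w|^2)$, we have
\[ \frac d{dt}\arg\zeta=\frac{2\pi}{\tau(E)}+O(\eps^{-1/2}|w|^2), \]
and the integral of the error is bounded.

It remains to bound the increment of $\theta=\arg\tilde v_w$. Differentiating $\operatorname{Im}(\tilde v_\zeta/\zeta)=0$ gives $|\beta'|\le C(|\tilde v_\zeta|+|w||\tilde v_w|)/|\zeta|\le C|\tilde v_w|$. So $\tilde v_w$ solves the system $\dot y_1=\lambda\eta_1$, $\dot\eta_1=\lambda y_1$ up to an error $O(\eps^{1/2}|\tilde v_w|)$. Thus $\dot\theta=\lambda\cos2\theta+O(\eps^{1/2})$. It follows that $\theta$ cannot cross $\pi\ZZ$ downwards or $\pi/2+\pi\ZZ$ upwards, and so it changes by at most $\pi$.
\end{proof}

Since $s(E)=O(\eps)$, Lemma \ref{l:rot} and \eqref{exc} give, for small $\eps_0$,
\begin{equation}\label{key}
S-\frac{s(E)}{2\pi}\rot\ \ge\ \frac D2-C .
\end{equation}
We will play this against an upper bound for $S$ which comes from plane topology.

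\begin{lemma}\label{l:plane}
Let $c:[0,1]\to\R^2$ be a simple regular $C^1$ arc, and let $\Theta$ be the oscillation of a continuous determination $\theta$ of $\arg c'$. Close the arc by its chord. The resulting curve has winding number at most $\Theta/2\pi+2$ in absolute value about every point not on it.
\end{lemma}

\begin{proof}
For $t_1\le t_2$, let $\psi(t_1,t_2)$ be the continuous determination of $\arg(c(t_2)-c(t_1))$ with $\psi(t,t)=\theta(t)$. Ostrowski's sharpening of Rolle's theorem \cite{Os,Ho} states that every value of $\psi$ is a value of $\theta$.

Let $q$ be off the curve, and let $c(t_0)$ be a point of the arc nearest to $q$. For $t\ne t_0$, the vectors $c(t)-q$ and $c(t)-c(t_0)$ make an acute angle. So the increment of $\arg(c-q)$ along the arc differs from $\psi(t_0,1)-\psi(0,t_0)$ by at most $2\pi$. The chord contributes at most $\pi$.
\end{proof}

\begin{proposition}\label{p:hom}
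For every $V\in\N$ and $0<\eps\le\eps_0$, the orbit $\gamma=\gamma_E$ has a homoclinic orbit.
\end{proposition}

\begin{proof}
We work in $\{p=E\}$, and write $W^u,W^s$ for the unstable and stable manifolds of $\gamma$. By \eqref{nf}, $B\cap\{y_1=0\}$ meets this level in a sphere, which $\gamma$ cuts into two open discs $\D^\pm=\{\pm\eta_1>0\}$. They are transverse to the flow. Hence $\omega$ is an area form on each of them, of total area $s=s(E)$. Put $\D=\D^+\cup\D^-$. Let $\Omega$ be the open set of points outside $\overline\D$ whose forward orbit meets $\D$. The point of first meeting depends smoothly on the point of $\Omega$.

\begin{claim}\label{cl}
Let $z(t)$, $0\le t\le1$, be a smooth path outside $\overline\D$ and transverse to $H_p$. Assume that distinct parameters in $[0,1)$ never give the same point of first meeting. If $z(0)\in\Omega$ and the path avoids $W^s$, then it lies in $\Omega$.
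\end{claim}

Suppose instead that $t_*$ is the first parameter with $z(t_*)\notin\Omega$. For $t<t_*$, consider the segment from $z(t)$ to its point of first meeting $c(t)$. Let $S(t)$, $D(t)$ and $\rot(t)$ refer to this segment and to $v=z'(t)$. The duration tends to infinity as $t\to t_*$. Also $D(t)\to\infty$. Otherwise, by Fatou's lemma, the forward orbit of $z(t_*)$ would have finite excess and would lie in $W^s$.

Identify the closure of the disc containing $c$ with the closed unit disc. Then $c$ is a simple regular arc; let $\theta(t)$ be its tangent angle. With constants independent of $t$, we have
\begin{equation}\label{turn}
\rot(t)=\pm\theta(t)+O(1).
\end{equation}
To see this, use \eqref{iso}. For a suitable sign, the function $\arg\det(H_p,e)\mp\arg e$ of a nonzero vector $e$ tangent to the open disc has a continuous real lift, which oscillates by at most $\pi$ on each tangent plane. For radial $e$ it extends continuously to the boundary, where $H_p$ is tangent to $\gamma$. So the lift is bounded. Since $\arg\det(H_p,z'(t))$ is bounded as well, \eqref{turn} follows.

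The form $\omega$ vanishes on the surface swept by the segments, so Stokes' theorem gives $S(t)=\int_{c[0,t]}\alpha+O(1)$. The integral of $\alpha$ over a closed curve in the disc is the integral of its winding number against $\omega$. Lemma \ref{l:plane}, \eqref{turn} and \eqref{pos} therefore yield
\[ S(t)\le\frac s{2\pi}\max_{[0,t]}\rot+O(1). \]
Together with \eqref{key}, this gives $D(t)\le\frac s\pi\bigl(\max_{[0,t]}\rot-\rot(t)\bigr)+O(1)$. If $\rot$ is bounded, then so is $D$. If not, $D$ is bounded along a sequence $t\to t_*$ at which $\rot$ attains new maxima. Both cases contradict $D(t)\to\infty$, and the claim is proved.

Now assume that there is no homoclinic orbit. We first show that $W^u$ or $W^s$ meets $\D$. By \eqref{nf}, an orbit starting on $\D^+$ stays in the wedge $0\le y_1\le2\eta_1$ while it is in $B$, and there $\dot y_1\ge c|w|$ and $|z|^2\le C(\eps+y_1^2)$. So for small $b>0$ the flow carries $\D^+$ diffeomorphically onto an open subset $\D'$ of the section $\{y_1=b\}$. As the initial point tends to $\gamma$, the transit time tends to infinity. Hence the frontier of $\D'$ is nonempty and lies in the circle $W^u_{\rm loc}\cap\{y_1=b\}$. Near a frontier point, $\D'$ contains one side of this circle.

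By Poincar\'e recurrence, $\Omega\cap\D'$ is dense in $\D'$. Join a point of $\Omega\cap\D'$ to the circle by a short embedded path lying in $\D'$ except for its endpoint. The injectivity assumption of Claim \ref{cl} holds because the first return map of $\D$ is injective. So either the endpoint lies in $\Omega$, and $W^u$ meets $\D$, or a point of $\D'$ lies in $W^s$, and $W^s$ meets $\D$.

The reversal $(x,\xi)\mapsto(x,-\xi)$ preserves $\gamma$ and exchanges $W^u$ and $W^s$. It maps $\D$ to another pair of transverse discs bounded by $\gamma$, for which the claim holds equally. We may therefore assume that $W^u$ meets $\D$.

Take a circle close to $\gamma$ which is a cross-section of the relevant branch of $W^u$. It contains a point of $\Omega$ and avoids $W^s$, so by the claim it lies in $\Omega$. Its image is a simple closed curve in one of the open discs. As $W^u$ is Lagrangian, this curve has action $\pm s$. But it encloses an area strictly less than $s$, a contradiction.
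\end{proof}

\section{Proof of Theorem \ref{t1}}\label{s:t1}

We will follow closed orbits as the energy decreases. The first lemma shows that their excess stays under control, however long they are.

\begin{lemma}\label{l:cont}
Consider a smooth family of closed orbits in $\Sigma\setminus Z$, parametrized by the energy $E$ in an interval with upper endpoint $E_2$, and with trace never equal to $2$. Then
\[ D(E)\le C_0D(E_2),\qquad
\Bigl|\frac{T(E)}{\tau(E)}-\frac{T(E_2)}{\tau(E_2)}\Bigr|\le C_0D(E_2)\log(1/\eps). \]
\end{lemma}

\begin{proof}
Take $\rot$ over one period. By \eqref{iso}, it lies in $2\pi\ZZ$ only if there is a positive multiplier, and in $\pi+2\pi\ZZ$ only if there is a negative one. The trace is always less than $2$ or always greater than $2$, so one of these two sets is avoided throughout the family. Hence there is an integer $m$, independent of $E$, with $|\rot-2\pi m|\le2\pi$.

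Put $\sigma(E)=S(E)-ms(E)$. Then $\sigma'=T-m\tau$, and \eqref{exc} gives $\sigma=D+k\sigma'$. Since $D\ge C^{-1}$, Lemma \ref{l:rot} gives
\begin{equation}\label{sig}
|\sigma'|=|T-m\tau|\le CD\log(1/\eps).
\end{equation}
As $k=O(\eps)$, we get $D/2\le\sigma\le2D$ for small $\eps_0$. Thus $|\sigma'|\le C\log(1/\eps)\,\sigma$. The logarithm is integrable at $\eps=0$, so Gronwall's inequality gives the first estimate. The second follows from \eqref{sig}.
\end{proof}

In particular the periods in such a family are bounded on any interval of energies bounded away from $E_c$. At the lower end of such an interval the family therefore has a limiting closed orbit, which leaves the interior of $B$. If its trace is not $2$, the implicit function theorem prolongs the family. By the uniqueness in that theorem, least periods remain least periods.

A \emph{loop} is a nonconstant orbit which tends to $z_0$ in both time directions. In the absence of loops, long orbits of bounded excess cannot survive down to $E_c$.

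\begin{lemma}\label{l:none}
Suppose that $V$ has no loop, and let $L>0$. There are $\eps_1,T_1>0$ and a neighbourhood $\N'$ of $V$ such that no potential in $\N'$ has a closed orbit outside $Z$ with $0<\eps\le\eps_1$, $T\ge T_1$ and $D\le L$.
\end{lemma}

\begin{proof}
Otherwise there are such orbits for potentials tending to $V$, with $\eps\to0$ and $T\to\infty$. Choose on each a point outside $B$, and pass to a limit. By Fatou's lemma we obtain a nonconstant orbit of $V$ with energy $E_c$ and total excess at most $L$. This is a loop.
\end{proof}

We recall the standard picture near a homoclinic orbit $\Gamma$ of $\gamma_E$. By \eqref{nf} the multipliers of $\gamma_E$ are $\Lambda^{\pm1}$ with $\Lambda>1$. In suitable $C^1$ coordinates the Poincar\'e map is $(a,b)\mapsto(\Lambda a,b/\Lambda)$. Following $\Gamma$ gives a map $G=(G_1,G_2)$ from a neighbourhood of a point $(a_0,0)$ to a neighbourhood of a point $(0,b_0)$. Put $d=\partial_aG_1(a_0,0)$. Then $\Gamma$ is transverse if and only if $d\ne0$. We call $\Gamma$ \emph{twisted} if $d<0$.

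If $d\neq0$, then for all large $n$ there is a closed orbit $c_n$ which follows $\Gamma$ once and then winds $n$ times around $\gamma_E$. Its least period, excess and trace satisfy
\begin{equation}\label{cn}
T(c_n)=n\tau(E)+O(1),\qquad D(c_n)\to D(\Gamma)<\infty,\qquad \operatorname{tr}c_n=(d+o(1))\Lambda^n .
\end{equation}
A twisted orbit persists under small changes of $V$, and $D(\Gamma)$ varies continuously.

\begin{lemma}\label{l:pert}
(a) Potentials without loops are dense in $\N$.

(b) If $\gamma_E$ has a nontransverse homoclinic orbit, then an arbitrarily small change of $V$ makes that orbit twisted.
\end{lemma}

\begin{proof}
Let $x(t)$ be the projection of a loop or of a homoclinic orbit. Take a point of it with $\dot x\ne0$, away from $x_0$ and from the projection of $\gamma_E$. This point is visited finitely many times. Two trajectories of equal energy which are tangent at a point coincide, up to translation and reversal of time. So the other visits either cross the arc transversally or retrace it.

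After moving the point slightly, we obtain a small disc in $X$ which the trajectory meets in a single arc $\{\phi=0\}$, with $d\phi\neq0$. The arc is traversed once, or twice in opposite directions. In the second case $x(t_1+t)=x(t_1-t)$ for some $t_1$. Given a solution $v=(Y,\Xi)$ of the Jacobi equation in $\ker dp\setminus\R H_p$, we can also arrange that $d\phi(Y)\neq0$ during the first traversal. Let $\chi\ge0$ be supported in the disc and positive somewhere on the arc.

(b) Take $v$ tangent to both $W^u$ and $W^s$, and put $V_\mu=V+\mu\chi\phi^2$. The homoclinic orbit and the local invariant manifolds are unchanged. Let $v_\mu$ solve the new Jacobi equation, with $v_\mu=v$ for $t\ll0$. For $t\gg0$,
\[ \omega(v,v_\mu)=2\mu\int\chi\,d\phi(Y)^2\,dt+O(\mu^2). \]
The left side is a fixed nonzero multiple of $d=d(\mu)$. So $d(\mu)$ takes both signs.

(a) Parametrize the two unstable separatrices of $z_0$ continuously in $V$. Fix a compact, forward invariant local stable manifold of $z_0$, also depending continuously on $V$. The set of $V$ for which a given separatrix lies on this manifold at a given integer time is closed. By Baire's theorem it suffices to show that it has empty interior.

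Let $V$ be an interior point, with its loop $x(t)$. If the loop is symmetric about a time $t_1$, take $v$ with $\Xi(t_1)=0$ and $0\ne Y(t_1)\perp\nabla V$. Then $Y(t_1+t)=Y(t_1-t)$. Otherwise take any $v$ as above. In both cases $\int\chi\,d\phi(Y)\,dt\ne0$.

Put $V_\mu=V+\mu\chi\phi$. Let $e(t)$ be the derivative at $\mu=0$ of the separatrix, parametrized so that $e=0$ for $t\ll0$. For small $\mu$ the separatrix lies, at a fixed late time, on a part of the stable manifold which does not depend on $\mu$. So $e$ is a multiple of $H_p$ for $t\gg0$, and there $\omega(v,e)=0$. But the variational equation gives $\frac d{dt}\omega(v,e)=\chi\,d\phi(Y)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
\emph{Step 1. If $V\in\N$ has no loop, then some $\gamma_E$ with $0<\eps<\eps_0$ has a homoclinic orbit which is twisted or nontransverse.}

Suppose not. Fix $E_2\in(E_c,E_c+\eps_0)$, and let $\Gamma$ be given by Proposition \ref{p:hom}. By \eqref{cn}, $\operatorname{tr}c_n>2$ for large $n$. Apply Lemma \ref{l:none} with $L=C_0(D(\Gamma)+1)$, and put $E_1=E_c+\eps_1$. We may assume $E_1<E_2$.

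Continue $c_n$ downwards in energy. By Lemma \ref{l:cont}, while $E\ge E_1$ the excess is at most $L$ and the period is comparable to $n$. So for large $n$ the family cannot reach $E_1$. It must end at a closed orbit $c_n'$ of trace $2$.

Pass to a subsequence along which the energies of the $c_n'$ converge to some $E\in[E_1,E_2]$ and the $c_n'$ converge in the Hausdorff metric. Every orbit in the limit has finite excess. It is therefore $\gamma_E$ or a homoclinic orbit. Each homoclinic orbit in the limit accounts for at least $C^{-1}$ of the excess of $c_n'$, so there are finitely many. They are all transverse, so the limit is a compact hyperbolic set. Closed orbits near it, at nearby energies, are then hyperbolic. This contradicts $\operatorname{tr}c_n'=2$.

\emph{Step 2.} The potentials having a twisted homoclinic orbit with $0<\eps<\eps_0$ form an open subset of $\N$. It is dense by Step 1 and Lemma \ref{l:pert}. By Lemma \ref{l:pert}(a) again, the potentials with such an orbit and with no loop are dense in $\N$.

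\emph{Step 3.} Let $V$ be such a potential, with a twisted orbit $\Gamma$ of energy $E_2$. Apply Lemma \ref{l:none} with $L=C_0(D(\Gamma)+2)$. Decrease $\eps_1$ and $\N'$ so that every potential in $\N'$ satisfies $E_1:=E_c+\eps_1<E_2<E_c+\eps_0$, and has a twisted orbit of energy $E_2$ and excess less than $D(\Gamma)+1$.

Fix any potential in $\N'$. Now $\operatorname{tr}c_n<-2$ for large $n$. Continue $c_n$ downwards as long as its trace is less than $2\cos1$. As in Step 1, the family cannot reach $E_1$. It therefore arrives at an orbit with trace $2\cos1$, energy in $\mathcal I_0=[E_1,E_2]$, least period comparable to $n$, and excess at most $L$. By \eqref{exc}, this is the required orbit.

The union of the sets $\N'$ is open and dense in $\N$. We intersect these unions over the finitely many saddles, and then take the union over all the neighbourhoods $\N$. This defines $\U$.
\end{proof}

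\section{Proof of Theorem \ref{t2} and the Main Theorem}\label{s:t2}

\subsection{Proof of Theorem \ref{t2}}
Call a quantity \emph{tame} if it is bounded by $e^{CT}$, where $C$ may depend on $N$ and on the number of derivatives involved, but not on the orbit or on $h$. Only finitely many such bounds are used. For large $C_N$, each of the positive powers of $h$ below therefore absorbs all tame factors.

\emph{Wave packets.} Write the orbit as $z(t)=(x(t),\xi(t))$. Rotating a parallel frame at constant speed, we get a $T$-periodic orthonormal frame along $x(t)$ with bounded derivatives. Use the coordinates $x=\exp_{x(t)}Y$, $Y\in\R^2$, with Riemannian density $j(t,Y)$. For $f\in\mathcal S(\R^2_q)$ put
\[ (\mathcal W_tf)(x)=h^{-1/2}\chi(Y)\,j(t,Y)^{-1/2}e^{i\xi(t)\cdot Y/h}f(h^{-1/2}Y), \]
where $\chi$ is a fixed cutoff equal to $1$ near $0$.

Conjugating by $\mathcal W_t$ and using Taylor's formula, we find
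\begin{align*}
P&\sim E_*+h^{1/2}p_1^w+hP_2+h^{3/2}P_3+\cdots,\\
hD_t+P&\sim E_*-\xi\cdot\dot x+h(D_t+K_2^w)+h^{3/2}K_3+\cdots .
\end{align*}
The $P_j$ and $K_j$ are polynomials in $(q,D_q)$ with bounded $T$-periodic coefficients, and $p_1=dp(z(t))$. The second line is the quantization of the Hamiltonian of the flow in the moving coordinates. It has no linear term because $z(t)$ is a trajectory, and its quadratic part $K_2(t)$ generates the linearized flow.

The monodromy $d\Phi_T$ splits into a shear fixing $H_p$ and a block conjugate to a rotation by $\pm1$. The two spectral projections are fixed polynomials in $d\Phi_T$, which is tame. So there is a tame linear symplectic map $\kappa_0$, sending $\partial_{q_1}$ to $H_p$, such that $\kappa_0^{-1}d\Phi_T\kappa_0=\exp(TH_{K_0})$, where
\[ K_0^w=\frac\beta2D_{q_1}^2+\frac\varpi2(D_{q_2}^2+q_2^2),\qquad \varpi T=\pm1, \]
and $\beta$ is tame. The family $\kappa(t)=d\Phi_t\,\kappa_0\exp(-tH_{K_0})$ is $T$-periodic and tame, and $\kappa(t)\partial_{q_1}=H_p(z(t))$. Its metaplectic lift satisfies $\mu(t+T)=(-1)^\iota\mu(t)$ for some $\iota\in\{0,1\}$.

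For $f=f(t,q)$ and a parameter $|a|\le2$ put
\[ [f](t)=\exp\Bigl(\frac ih\int_0^t\xi\cdot\dot x\,dt'+iat\Bigr)\,\mathcal W_t\,\mu(t)f(t). \]
The expansions above become
\begin{align}
(hD_t+P-E_*)[f]&=h[\mathcal Lf],&\mathcal L&\sim D_t+a+K_0^w+\sum_{j\ge1}h^{j/2}L_j,\label{L}\\
hD_t[f]&=-h^{1/2}[\mathcal Kf],&\mathcal K&\sim D_{q_1}-h^{1/2}D_t+\sum_{j\ge1}h^{j/2}L_j'.\label{K}
\end{align}
Here $L_j$ and $L_j'$ are polynomials in $(q,D_q,a)$ with tame $T$-periodic coefficients. If $f$ has tame Schwartz seminorms, then truncating these expansions gives $L^2$ errors bounded by a tame multiple of the first omitted power of $h$. If $f$ is $T$-periodic, then so is $[f]$, provided that
\begin{equation}\label{BS}
S/h+aT\in\pi\iota+2\pi\ZZ .
\end{equation}

\emph{The formal solution.} Let $\mathcal H$ be the space of functions $\pi^{-1/2}e^{-|q|^2/2}$ times a polynomial in $q$ with smooth $T$-periodic coefficients. Let $f_0=\pi^{-1/2}e^{-|q|^2/2}$. For each $b\in\mathcal H$ there are $f,g\in\mathcal H$ and $e\in\C$, depending linearly and tamely on $b$, with
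\begin{equation}\label{hom}
(D_t+K_0^w-\varpi/2)f=b+ef_0+D_{q_1}g .
\end{equation}
Indeed, modulo $D_{q_1}\mathcal H$ we may drop the term $\frac\beta2D_{q_1}^2$ and assume that $b=e^{-q_1^2/2}\sum_lb_l(t)H_l(q_2)$, where the $H_l$ are Hermite functions. For $l\ge1$, the operator $D_t+l\varpi$ is invertible on $T$-periodic functions, with an inverse of norm at most $T/|1-e^{il}|$. For $l=0$ we choose $e$ to cancel the mean of $b_0$.

Start with $f_0$ and $g_0=\frac\beta2D_{q_1}f_0$, and apply \eqref{hom} at each order. We obtain finite sums
\[ f=\sum_{j\ge0}h^{j/2}f_j,\qquad g=\sum_{j\ge0}h^{j/2}g_j,\qquad e=a+\frac\varpi2+\sum_{j\ge1}h^{j/2}e_j(a), \]
whose coefficients are tame and polynomial in $a$, such that $(\mathcal L-e)f=\mathcal Kg$ modulo $h^{N+1}$. Assume \eqref{BS} and put $v=\int_0^T[f](t)\,dt$. The integral of the derivative of a periodic function vanishes. Hence \eqref{L} and \eqref{K} give
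\begin{equation}\label{qm}
\|(P-E_*-he)v\|\le e^{CT}h^{N+1}.
\end{equation}

\emph{The norm of $v$.} The Poincar\'e map at $z(0)$ is defined on a ball of radius $e^{-CT}$ and has tame second derivatives. Its differential minus the identity has determinant $2-2\cos1$, and so has a tame inverse. Thus $z(0)$ is the only fixed point in a ball of radius $e^{-C'T}$. Since $T$ is the least period, $\dist(z(t),z(0))\le h^{2/5}$ implies $|t|\le Ch^{2/5}$ modulo $T$. For the other values of $t$, the packets $[f](t)$ and $\psi=[f_0](0)$ are far apart on the scale $h^{1/2}$. Their inner product is $O(e^{CT}h)$, by decay in $q$ or by integration by parts.

For $|t|\le Ch^{2/5}$ put $\psi(t)=[f_0(q_1+h^{-1/2}t,q_2)](t)$. This profile is annihilated by $D_{q_1}-h^{1/2}D_t$, and the rest of $\mathcal K$ is $h^{1/2}$ times a term of at most quadratic growth. So \eqref{K} gives $\|\partial_t\psi(t)\|\le e^{CT}(1+t^2/h)$, and hence $\|\psi(t)-\psi\|\le e^{CT}h^{1/5}$. Moreover $\langle[f](t),\psi(t)\rangle=e^{-t^2/4h}+O(e^{CT}h^{1/2})$. Integrating, we get
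\[ \langle v,\psi\rangle=2\sqrt{\pi h}+O(e^{CT}h^{3/5}). \]
Thus $\|v\|\ge h^{1/2}$. By \eqref{qm} and the spectral theorem, $E_*+h\operatorname{Re}e$ is within $h^N$ of $\operatorname{Spec}P(h)$.

\emph{Dependence on $h$.} Choose a continuous solution $a(h)$ of \eqref{BS} with $|a(h_1)|\le\pi/T\le1$. Then $a'(h)=S/(Th^2)$. Since $S/T$ is bounded, $|a|\le2$ on $[h_1,h_1+h_1^3]$. Put $\widetilde E(h)=E_*+h\operatorname{Re}e$, evaluated at $a=a(h)$. We have $|e|\le4$, $\partial_ae=1+O(e^{CT}h^{1/2})$ and $\partial_he=O(e^{CT}h^{-1/2})$. Therefore $h\widetilde E'(h)=S/T+O(e^{CT}h^{1/2})$, and the theorem follows. \qed

\subsection{Proof of the Main Theorem}
The proof of Theorem \ref{t1} places $\mathcal I_0$ in $(E_c,E_c+\eps_0)$. Let $\mathcal I$ be a compact subinterval of $(E_c,E_c+\eps_0)$ with $\mathcal I_0$ in its interior. Let $\chi$ be supported in the interior of $\mathcal I$ and equal to $1$ near $\mathcal I_0$.

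Let $u$ be a normalized eigenfunction whose eigenvalue $E$ satisfies $\chi(E)=1$. Since $\langle[P,\operatorname{Op}_h(\chi(p)^2F)]u,u\rangle=0$, we have
\[ \langle\operatorname{Op}_h(\chi(p)^2\varrho)u,u\rangle=2\|h\nabla u\|^2-k(E)+O(h). \]
If $Q$ is as in the statement, Lemma \ref{l:vir} shows that $|\sigma_h(Q)|^2\le C_Q\varrho$ on the support of $\chi(p)$. The sharp G\aa rding inequality then gives
\begin{equation}\label{gar}
\|Qu\|^2\le C_Q\bigl(2\|h\nabla u\|^2-k(E)\bigr)+O(h).
\end{equation}
It remains to find eigenfunctions for which the bracket is $O(1/\log(1/h))$.

Put $N=M+7$, and divide $(0,h_0)$ into intervals of the form $[h_1,h_1+h_1^3]$. Fix one of them and put $\ell=\log(1/h_1)$. Theorem \ref{t1} provides an orbit with $\ell/C\le T\le\ell/C_N$ and $S/T\le k(E_*)+C/\ell$. Let $\widetilde E$ be given by Theorem \ref{t2}. We use $\varsigma=h^2$ as the parameter, and put
\[ b=\frac S{2Th_1^2},\qquad \kappa=\frac1{h_1^2\ell}. \]
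Then $|d\widetilde E/d\varsigma-b|\le\kappa$ if $h_0$ is small.

Let $E_1(\varsigma)\le E_2(\varsigma)\le\cdots$ now denote the eigenvalues of $-\varsigma\Delta_g+V$. By Weyl's law, only indices $j\le Ch^{-2}$ come near $\widetilde E$. By analytic perturbation theory, these $E_j$ are piecewise analytic on our interval. Outside a finite set, which we put into $\mathcal E$, we have $dE_j/d\varsigma=\|\nabla u\|^2$ for a normalized eigenfunction $u$ with eigenvalue $E_j$.

The sum $E_1+\dots+E_j$ is a minimum of affine functions of $\varsigma$, hence concave. Its derivative lies between $0$ and $Ch^{-4}$. So $dE_j/d\varsigma$ has total variation at most $Ch^{-4}$. We can therefore cut the interval into at most $Ch^{-2}\ell$ pieces, in the interior of each of which $dE_j/d\varsigma$ oscillates by at most $\kappa$.

Call $\varsigma$ \emph{bad} if, for some $j$,
\[ |E_j-\widetilde E|\le h^N\qquad\text{and}\qquad dE_j/d\varsigma>b+3\kappa . \]
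If a piece contains in its interior a point which is bad for $j$, then $d(E_j-\widetilde E)/d\varsigma\ge\kappa$ throughout the piece. The points of the piece which are bad for $j$ then have measure at most $Ch^N/\kappa$. Summing over pieces and over $j$, the bad $\varsigma$ have measure at most $Ch^{N-2}\ell^2$. The corresponding $h$ fill a proportion at most $Ch^{N-6}\ell^2\le h^M$ of $[h_1,h_1+h_1^3]$. We put them into $\mathcal E$, which then has the required measure.

Let $h\notin\mathcal E$. By Theorem \ref{t2}, some eigenvalue $E=E_j$ is within $h^N$ of $\widetilde E(h)$. Since $h^2$ is not bad, a corresponding eigenfunction satisfies
\[ 2\|h\nabla u\|^2\le2h^2(b+3\kappa)\le\frac ST+\frac C\ell\le k(E)+\frac C{\log(1/h)} . \]
With \eqref{gar}, this proves \eqref{main}.

Finally suppose that $E(h)\to E$ along a sequence, and that $A$ is microlocally the identity near $\gamma_E$. Apply \eqref{main} to $Q=(I-A)\chi_1(P)$, where $\chi_1$ equals $1$ near $E$ and has sufficiently small support. This gives the estimate for $I-A$. Any semiclassical measure of the sequence is thus an invariant probability measure carried by $\gamma_E$, and there is only one such measure. \qed

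\section{An Application: Concentration at the Saddle Point}\label{s:app}

\begin{corollary}
There is a residual set of $V\in C^\infty(X;\R)$ for which every saddle $x_0$ has the following properties.

(i) There are energies $E_j\downarrow V(x_0)$ such that the invariant probability measure on each hyperbolic orbit $\gamma_{E_j}$ is a semiclassical measure of eigenfunctions of $P(h)$.

(ii) There is a sequence of normalized eigenfunctions, with $h\to0$ and eigenvalues tending to $V(x_0)$, such that $|u|^2dx\rightharpoonup\delta_{x_0}$.
\end{corollary}

\begin{proof}
Intersect the sets $\U$ for $\delta=1/j$, $j\ge1$. The Main Theorem gives (i). The orbits $\gamma_{E_j}$ shrink to $(x_0,0)$, so a diagonal argument gives (ii).
\end{proof}

\end{document}
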